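\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Ab}{\mathcal{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Cusp forms and Pixton's conjecture]{Cusp forms and the failure of\\ Pixton's conjecture in cohomology}
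\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Pixton's relations arise from the semisimple cohomological field theory of $3$-spin curves. They have been conjectured to span all tautological relations on $\Mbar_{g,n}$, both in Chow and in cohomology. We disprove the conjecture in cohomology. The cusp form of weight $18$ for $\mathrm{SL}_2(\Z)$ yields a relation in $H^{18}(\Mbar_{2,14},\Q)$ outside the span of Pixton's, and cusp forms of higher weight show that the relations in genus $2$ are not finitely generated. The cohomological conjecture then fails for all but finitely many $(g,n)$ with $g\geq 2$. The conjecture in Chow is shown to be incompatible with Voevodsky's nilpotence conjecture.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{Tautological relations}
Let $\Mbar_{g,n}$ be the moduli stack of complex stable curves of genus $g$ with $n$ markings. All cohomology and Chow groups have $\Q$-coefficients. A stable graph $\Gamma$ determines a gluing map
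$$\xi_\Gamma:\prod_{v}\Mbar_{g(v),n(v)}\to\Mbar_{g,n}\,.$$
The {\em strata algebra} $\St^*_{g,n}$ has a basis consisting of stable graphs with a monomial in the $\psi$ and $\kappa$ classes at each vertex \cite{GP,Pix}. It is graded by codimension. Push-forward along the maps $\xi_\Gamma$ defines homomorphisms
$$\St^d_{g,n}\to CH^d(\Mbar_{g,n})\to H^{2d}(\Mbar_{g,n})\,.$$
The images of $\St^*_{g,n}$ are the tautological rings $R^*(\Mbar_{g,n})$ and $RH^*(\Mbar_{g,n})$. By a {\em relation}, we mean a homogeneous element of $\St^*_{g,n}$ which vanishes in cohomology.

\subsection{Pixton's conjecture}
Pixton \cite{Pix} defined explicit ideals $\PP_{g,n}\subset\St^*_{g,n}$ extending the Faber-Zagier relations. Pandharipande, Pixton, and Zvonkine \cite{PPZ} proved that $\PP_{g,n}$ vanishes in cohomology by applying the Givental-Teleman classification \cite{Tel} to Witten's $3$-spin class. Janda \cite{Jan} proved the vanishing in Chow.

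\vspace{6pt}
\noindent{\bf Pixton's conjecture} \cite{Pix,Pan}{\bf .} {\em The ideal $\PP_{g,n}$ is the kernel of both}
$$\St^*_{g,n}\to R^*(\Mbar_{g,n})\qquad\text{\em and}\qquad \St^*_{g,n}\to RH^*(\Mbar_{g,n})\,.$$

We refer to the two assertions as the conjecture {\em in Chow} and the conjecture {\em in cohomology}. The second implies the first. Both are true in genus $0$ by Keel \cite{Keel} and in genus $1$ by Getzler and Petersen \cite{Get,Pet1}. Janda \cite{Jan2} showed that the relations obtained from pole cancellation in other generically semisimple cohomological field theories already lie in $\PP$.

The ring $RH^*(\Mbar_{2,n})$ fails to be Gorenstein starting at $n=20$, by Petersen and Tommasi \cite{PT,Pet3}. Such a failure need not contradict Pixton's conjecture. Indeed, Canning, Larson, and Schmitt \cite{CLS} proved Pixton's relations to be complete on several moduli spaces of compact type whose tautological rings are not Gorenstein.

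\subsection{Genus $2$}
Let $s_k$ be the dimension of the space of cusp forms of weight $k$ for $\mathrm{SL}_2(\Z)$. Irreducible representations of the symmetric group $S_n$ are indexed by partitions, with $(n)$ the trivial representation. Let $(2^a)$ be the partition with $a$ rows of length $2$.

\begin{thm}\label{main}
Let $a\geq 7$ be odd. The kernel of
$$\St^{a+2}_{2,2a}\big/\PP^{a+2}_{2,2a}\ \longrightarrow\ H^{2a+4}(\Mbar_{2,2a})$$
contains the representation $(2^a)$ of $S_{2a}$ with multiplicity at least $s_{2a+4}$. In particular, Pixton's conjecture in cohomology is false for $\Mbar_{2,14}$.
\end{thm}

For $a=7$, we have $s_{18}=1$ and obtain $429$ relations in codimension $9$ which are independent modulo $\PP$. The new relations are supported on the divisor of curves with a nonseparating node. We construct them by Hodge theory and do not write them as explicit graph sums.

No finite list of additional relations repairs the conjecture. The {\em consequences} of a set of relations are obtained by pulling back along forgetful maps, multiplying by $\psi$ and $\kappa$ classes, pushing forward along forgetful maps, inserting the result at a vertex of a decorated graph, and taking linear combinations.

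\begin{thm}\label{infinite}
For every $m$, there is a relation in genus $2$ which is not a consequence of Pixton's relations together with all relations with at most $m$ markings.
\end{thm}

In contrast, the relations among strata in genus $0$ and $1$ are generated by the WDVV and Getzler relations, each of which has $4$ markings.

\subsection{Higher genus}
The relations of Theorem \ref{main} propagate by gluing.

\begin{thm}\label{higher}
Let $g\geq 2$. Pixton's conjecture in cohomology is false for $\Mbar_{g,n}$ if $n\geq 15$ or $g\geq 135$.
\end{thm}

We have not tried to optimize the bounds.

\subsection{The Chow ring}
Fix a relation $\rho\in\St^9_{2,14}\setminus\PP_{2,14}$. Its class
$$[\rho]\in R^9(\Mbar_{2,14})$$
is homologically trivial. We do not decide whether $[\rho]$ vanishes, and the conjecture in Chow is not settled here. However, it now has the following implication.

\begin{thm}\label{chow}
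If Pixton's conjecture in Chow holds for all $(g,n)$, then
$$[\rho]^{\times N}\neq 0\ \in\ CH^{9N}\big((\Mbar_{2,14})^N\big)\qquad\text{for all }N\geq 1\,.$$
\end{thm}

By the case $N=1$, either the conjecture in Chow is false or $R^*(\Mbar_{2,14})\to RH^*(\Mbar_{2,14})$ is not injective. Voevodsky's conjecture \cite{Voe} predicts that every numerically trivial cycle on a nonsingular projective variety has a vanishing external power. Applied to the pull-back of $[\rho]$ to a nonsingular projective cover of $\Mbar_{2,14}$, it implies that Pixton's conjecture is false in Chow as well.

\subsection{Plan of proof}
An odd cohomology class on an open set, with weight one more than its degree, gives a relation among classes supported on the complement. This is the method used in genus $1$ in \cite{Get,Pet1}. In genus $2$, such classes occur in the Eisenstein cohomology of the moduli space of abelian surfaces. They are attached to cusp forms whose $L$-function vanishes at the center, and were studied by Harder \cite{Har} as a source of mixed motives. We take their existence from Petersen's calculation \cite{Pet2} and turn them into tautological relations in Section \ref{cusp}.

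The main point is to show that the resulting relations are not in $\PP$. The $3$-spin theory has rank $2$, so each of its basic relations is symmetric in two sets of markings. The symmetry of the generators of $\PP$ was already noted in \cite{Pix}. In Section \ref{rows}, we prove that a {\em primitive} element of $\PP$ of codimension $a+2$ on $\Mbar_{2,2a}$ can involve the partition $(2^a)$ only if $a\leq 6$.

Primitivity is defined by correspondences in Section \ref{corr}. The projectors and twisted classes used there are those of Kawazumi-Morita \cite{KM} and Petersen-Tavakol-Yin \cite{PTY}. We let them act on the space of relations rather than on cohomology.

\section{Strata algebras}

\subsection{Operations}\label{ops}
We allow decorations of arbitrary degree in $\St^*_{g,n}$, and markings indexed by any finite set. A decorated graph is {\em overloaded} if the decoration at some vertex $v$ has degree greater than $\dim\Mbar_{g(v),n(v)}$. Overloaded graphs are often omitted from the strata algebra. We include them in $\PP$ instead.

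We write $\pi$ for a forgetful map and $\pi_I$ for the map forgetting the markings in $I$. Products, pull-backs, and push-forwards along forgetful and gluing maps are defined on the strata algebras by the standard formulas \cite{AC,GP,Pix}. Modulo relations inserted at vertices of genus $0$, they satisfy functoriality, the projection formula, and base change,\footnote{These are identities among graphs with rational tails attached at a vertex. They depend on the genus of the vertex only through the scalar $\kappa_0$, and polynomially so. They can therefore be checked in large genus, where such graphs satisfy no relations in a given degree besides those from the tails, by \cite{Loo,FM}.}
\begin{equation}\label{bc}
\pi_J^*\,\pi_{I*}=\pi_{I*}\,\pi_J^*\qquad\text{for }I\cap J=\emptyset\,.
\end{equation}

Given a set $\G$ of relations closed under relabeling, let $\langle\G\rangle$ be the span of the classes
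\begin{equation}\label{conseq}
\xi_{\Gamma*}\big(\pi_*(\mu R)\otimes w\big)\,.
\end{equation}
Here, $R\in\G$, $\mu$ is a monomial in the $\psi$ classes, $\pi_*(\mu R)$ is placed at one vertex of $\Gamma$, and $w$ is a decoration of the other vertices. If $\G$ is closed under forgetful pull-back, multiplication by $\kappa$ classes is accounted for by $\pi_*$, and $\langle\G\rangle$ is the space of consequences of $\G$.

\subsection{The $3$-spin relations}\label{spin}
For $A=(a_1,\ldots,a_n)\in\{0,1\}^n$ and $d\geq0$, let
$$R^d_{g,A}\in\St^d_{g,n}$$
be the graph sum defined in \cite{PPZ}. Up to normalization, it is the degree $d$ part of Givental's formula for the shifted $3$-spin theory. It is a relation if
\begin{equation}\label{range}
3d>g-1+\sum_i a_i\,,
\end{equation}
and is then called a {\em $3$-spin relation}. We need only the following properties, see \cite{Pix} and \cite[Sections 2 and 3]{PPZ}.
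\begin{enumerate}
\item[(i)] $R^d_{g,A}$ is invariant under the permutations of the markings which preserve $A$.
\item[(ii)] The pull-back of $R^d_{g,A}$ to a separating boundary divisor is a linear combination of the classes
$$R^{d_1}_{g_1,(A_1,e)}\otimes R^{d_2}_{g_2,(A_2,1-e)}\,,\qquad d_1+d_2=d\,,\quad e\in\{0,1\}\,.$$
\item[(iii)] $\PP$ is spanned by the overloaded graphs and the classes \eqref{conseq} with $R$ a $3$-spin relation.
\item[(iv)] The ideals $\PP_{g,n}$ are closed under forgetful push-forward, and
$$\xi_\Gamma^*\PP_{g,n}\ \subset\ \sum_v\ \PP_{g(v),n(v)}\otimes\bigotimes_{v'\neq v}\St^*_{g(v'),n(v')}\,.$$
\end{enumerate}
Properties (i) and (ii) are axioms of a cohomological field theory. For Givental's graph sum, they are formal identities in the strata algebras. If \eqref{range} holds, then in each term of (ii) at least one factor also satisfies \eqref{range}.

\subsection{Cohomology with supports}\label{supports}
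Until Section \ref{last}, the genus is $2$. Let $U_n\subset\Mbar_{2,n}$ be the inverse image of $\M_2\subset\Mbar_2$, and let $Z_n$ be the complement. We have an exact sequence
\begin{equation}\label{les}
H^{k-1}(\Mbar_{2,n})\to H^{k-1}(U_n)\xrightarrow{\ \partial\ }H^k_{Z_n}(\Mbar_{2,n})\to H^k(\Mbar_{2,n})\,.
\end{equation}

The graphs having a vertex of genus $2$ span a subalgebra of $\St^*_{2,n}$. Let $\sT_n$ be its quotient by the relations inserted at vertices of genus $0$. Every other graph defines a class with supports in $Z_n$. We obtain a map
$$\cl:\ \St^d_{2,n}\ \longrightarrow\ \sA^d_n=\sT^d_n\oplus H^{2d}_{Z_n}(\Mbar_{2,n})\,.$$
The map $\cl$ kills every graph with a relation inserted at a vertex of genus at most $1$. It sends relations to
$$\sN_n=\ker\big(\sA_n\to H^*(\Mbar_{2,n})\big)\,.$$

For a set $S$ of at least $2$ markings, let
$$\xi_S:\Mbar_{2,S^c\cup\{\bullet\}}\times\Mbar_{0,S\cup\{\star\}}\to\Mbar_{2,n}$$
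be the boundary divisor with a rational tail, and let $\delta_S\in\sT_n$ be its class. The spaces $\sA_n$ carry the following operations, defined separately on the two summands:
$$\text{multiplication by }\sT_n\,,\qquad \pi^*\,,\qquad\pi_*\,,\qquad y\mapsto\xi_{S*}(y\otimes w)\,,$$
where $w\in H^*(\Mbar_{0,S\cup\{\star\}})$. The operations commute with $\cl$ and preserve $\sN$. On the second summand, they are compatible with \eqref{les}.

The rules of Section \ref{ops} hold on both summands. For the second, \eqref{bc} holds because forgetful maps are flat and $\Mbar_{2,n+2}$ is birational to the fiber square of $\Mbar_{2,n+1}\to\Mbar_{2,n}$.

\section{Correspondences}\label{corr}

\subsection{Kernels}
We define classes in $\sT_n$ by pull-back:
\begin{enumerate}
\item[$\bullet$] $K_i$ from the class $\psi_i$ on $\Mbar_{2,\{i\}}$,
\item[$\bullet$] $D_{ij}$ from the class $\delta_{\{i,j\}}$ on $\Mbar_{2,\{i,j\}}$,
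\item[$\bullet$] $\bar\kappa_c$ from the class $\kappa_c$ on $\Mbar_2$, with $\bar\kappa_0=2$.
\end{enumerate}
Let $\sF_n\subset\sT_n$ be the subalgebra which they generate. For distinct indices, we have the usual rules
\begin{equation}\label{rules}
\begin{gathered}
D_{ij}K_i=D_{ij}K_j\,,\qquad D_{ij}^2=-D_{ij}K_i\,,\qquad D_{ij}D_{ik}=D_{ij}D_{jk}\,,\\
\pi_{i*}1=0\,,\qquad\pi_{i*}D_{ij}=1\,,\qquad\pi_{i*}K_i^{c+1}=\bar\kappa_c\,.
\end{gathered}
\end{equation}
In particular, the algebras $\sF_n$ are closed under $\pi^*$ and $\pi_*$.

Let $I$ and $J$ be disjoint sets of {\em inner} and {\em outer} markings. A {\em kernel} $t\in\sF_{I\sqcup J}$ defines an operator
$$\sA_I\to\sA_J\,,\qquad t(x)=\pi_{I*}\big(t\cdot\pi_J^*x\big)\,.$$
By \eqref{bc} and the projection formula, the composition of the operators with kernels $t\in\sF_{I\sqcup J}$ and $t'\in\sF_{J\sqcup L}$ has kernel $\pi_{J*}(tt')$.

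\subsection{Rational tails}
A set $\G\subset\bigcup_n\sA_n$ is {\em closed under splitting} if, for every $R\in\G$ and every $S$,
\begin{equation}\label{split}
\delta_S\cdot R=\sum_j\xi_{S*}(R_j\otimes w_j)\qquad\text{with }R_j\in\G\,.
\end{equation}

\begin{lem}\label{tails}
Let $t$ be a kernel.
\begin{enumerate}
\item[(a)] We have $t\big(\xi_{S*}(y\otimes w)\big)=\big(\int w\big)\cdot t'(y)$ for a kernel $t'$.
\item[(b)] Let $\G$ be closed under splitting. Let $x$ be a class \eqref{conseq} with $\pi_*(\mu R)$ placed at a vertex of genus $2$. Then, $t(x)$ is a sum of classes $t'(R')$ with $t'$ a kernel and $R'\in\G$.
\item[(c)] If $x\in\sT_I$, then $t(x)\in\sF_J$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i,j\in S$ and $k\notin S$, we have
$$\xi_S^*K_i=K_\bullet\,,\qquad\xi_S^*D_{ij}=-K_\bullet\,,\qquad\xi_S^*D_{ik}=D_{\bullet k}\,.$$
Let $x=\xi_{S*}(y\otimes w)$. The class $\pi_J^*x$ is a sum of push-forwards along maps $\xi_{S'}$ with $S\subset S'$. Hence, for $i,j\in S$ and every other marking $k$, it is killed by
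$$K_i-K_j\,,\qquad D_{ij}+K_i\,,\qquad D_{ik}-D_{jk}\,.$$
We may thus replace $t$ by a kernel $t'$ involving only one marking of $S$. By \eqref{bc}, we may forget the other markings of $S$ first. The push-forward of $x$ along this map is $(\int w)\,y$, which proves (a).

For (b), we remove the rational trees of $\Gamma$ by (a). Also $t(\pi_*y)=t(y)$, where the kernel on the right does not involve the forgotten markings. So we may assume $x=\mu R$. We use induction on the number of markings, and then on the degree of $\mu$. Write $\mu=\psi_i\mu'$. Since $\psi_i=K_i+\sum_{S\ni i}\delta_S$,
$$t(\mu R)=(tK_i)(\mu'R)+\sum_{S\ni i}t(\mu'\delta_SR)\,.$$
The first term has a monomial of lower degree. By \eqref{split} and (a), the others are sums of classes $t'(\mu''R_j)$ with fewer markings.

Monomials in $\psi$ and $\kappa$ classes are linear combinations of forgetful push-forwards of monomials in $\psi$ classes \cite{AC}. So (c) is the case of (b) where $\G$ consists of the units $1\in\sT_n$.
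\end{proof}

\subsection{The projector}\label{proj}
Define
$$p_i=\frac{K_i}{2}-\frac{\bar\kappa_1}{8}\,,\qquad b_{ij}=D_{ij}-p_i-p_j\,.$$
By \eqref{rules}, we have $\pi_{i*}p_i=1$ and $\pi_{i*}p_i^2=0$. Hence,
\begin{equation}\label{brules}
\pi_{i*}b_{ij}=0\,,\qquad\pi_{i*}(p_ib_{ij})=0\,,\qquad\pi_{i*}(b_{ij}b_{ik})=b_{jk}\,,\qquad\pi_{ij*}(b_{ij}^2)=-4\,.
\end{equation}
Let $\Pi$ be the operator on $\sA_n$ with kernel $\prod_{i=1}^nb_{ii'}$, where $i'$ is an outer copy of the marking $i$. By \eqref{brules}, $\Pi$ is an idempotent. It preserves codimension and commutes with $S_n$. Let
$$\sM_n=\Pi\,\sN_n\,.$$
The {\em index} of an element $x\in\Pi\sA_n^d$ is
$$\ind(x)=2d-n\,.$$

Kernels also act on the cohomology of the spaces $U_n$. Let $f:\mathcal{C}^n\to\M_2$ be the fiber power of the universal curve, and let $\beta:U_n\to\mathcal{C}^n$ be the birational contraction of the rational tails. On $U_{I\sqcup J}$, a kernel $t$ is pulled back from $\mathcal{C}^{I\sqcup J}$. It therefore acts as $\beta^*\circ t\circ\beta_*$, where $t$ is now a relative correspondence over $\M_2$.

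Let $\V$ be the local system on $\M_2$ with fiber $H^1(C)$. On the fibers, $b_{ij}$ is the $H^1\otimes H^1$ component of the diagonal. So $\Pi$ projects $Rf_*\Q$ onto a summand $\V^{\otimes n}[-n]$, and
\begin{equation}\label{image}
\Pi\,H^k(U_n)\cong H^{k-n}(\M_2,\V^{\otimes n})\,.
\end{equation}
Since $H^1(C)$ is odd, the action of $S_n$ on the markings corresponds to the permutation action on $\V^{\otimes n}$ twisted by the sign.

\subsection{Blocks}
For a set $S$ of markings and $c\geq0$, define the {\em block}
$$\theta_{S,c}=\pi_{0*}\Big(K_0^c\prod_{i\in S}b_{0i}\Big)\,,$$
where $0$ is an auxiliary marking. The block is symmetric in $S$, has codimension $|S|+c-1$, and has index
$$\ind(\theta_{S,c})=|S|+2c-2\,.$$
The blocks of negative index vanish. Those of index $0$ are the scalar $\theta_{\emptyset,1}=2$ and the {\em pairs} $\theta_{\{i,j\},0}=b_{ij}$. The others are called {\em positive}.

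A {\em standard monomial} is a product of pairs, positive blocks, and classes $p_i$ in which each marking occurs in at most one factor.

\begin{lem}\label{standard}
The standard monomials span $\sF_n$. Composing a standard monomial with the kernel $b_{ii'}$ at the marking $i$ renames $i$ as $i'$ if $i$ belongs to a block, and yields $0$ otherwise.
\end{lem}

\begin{proof}
By \eqref{rules}, $\sF_n$ is spanned by products of the classes $\bar\kappa_c=\theta_{\emptyset,c+1}$ and of classes
$$\pi_{0*}\Big(K_0^c\prod_{i\in S}D_{0i}\Big)$$
for disjoint sets $S$. Substitute $D_{0i}=b_{0i}+p_0+p_i$ and expand. The second claim follows from \eqref{brules}.
\end{proof}

\begin{lem}\label{negative}
An element of $\sM_n$ of negative index is $0$.
\end{lem}

\begin{proof}
Let $y=(y',y'')\in\sM_n^d$ with $2d<n$. By Lemma \ref{tails}(c), $y'=\Pi y'$ lies in $\sF_n$. By Lemma \ref{standard}, $y'$ is a linear combination of products of blocks covering all the markings. Such products have nonnegative index, so $y'=0$.

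Since $y\in\sN_n$, we then have $y''=\partial u$ with $u\in H^{2d-1}(U_n)$. Hence $y''=\Pi y''=\partial\,\Pi u$, which vanishes by \eqref{image}.
\end{proof}

\subsection{Contractions}
Define the contraction $c_{ij}:\sM_n\to\sM_{n-2}$ and the endomorphism $e_{ij}$ of $\sM_n$ by
$$c_{ij}(x)=\pi_{ij*}(b_{ij}x)\,,\qquad e_{ij}(x)=b_{ij}\cdot\pi_{ij}^*c_{ij}(x)\,.$$
An element of $\sM_n$ is {\em primitive} if it is killed by all contractions. It has {\em type} $\nu$ if it lies in the $\nu$-isotypic component for $S_n$.

Let $\sB^r\subset\sM_n$ be the span of the classes
\begin{equation}\label{pairs}
b_{i_1j_1}\cdots b_{i_rj_r}\cdot\pi^*w\,,\qquad w\in\sM_{n-2r}\,,
\end{equation}
where the $r$ pairs are disjoint and $\pi$ forgets their $2r$ markings.

\begin{lem}\label{brauer}
Let $n=2a$. A primitive element of $\sB^1$ of type $(2^a)$ is $0$.
\end{lem}

\begin{proof}
Let $\sigma_{ij}$ be the transposition of $i$ and $j$, and let
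$$C=\sum_{i<j}\sigma_{ij}\,,\qquad E=\sum_{i<j}e_{ij}\,.$$
The difference $C-E$ is the standard central element of the Brauer algebra \cite{Naz}. Let $x=b_{12}\,\pi^*w$ with $w\in\sM_{n-2}$. By \eqref{brules},
$$\sigma_{12}x=x\,,\qquad e_{12}x=-4x\,,\qquad e_{1k}x=\sigma_{2k}x\,,\qquad e_{2k}x=\sigma_{1k}x$$
for $k>2$. Therefore,
\begin{equation}\label{casimir}
(C-E)(b_{12}\,\pi^*w)=b_{12}\,\pi^*\big((C-E+5)\,w\big)\,.
\end{equation}
In particular, $E$ preserves each $\sB^r$. It also commutes with $S_n$.

On elements of type $\mu$, the operator $C$ is multiplication by the content
$$\ct(\mu)=\sum_{(i,j)\in\mu}(j-i)\,,$$
where $i$ is the row and $j$ is the column of a box. Let $\sB^r_\mu$ be the span of the classes \eqref{pairs} with $w$ of type $\mu$. Every term of $Ew$ contains a pair. So by \eqref{casimir}, $C-E$ acts on the image of $\sB^r_\mu$ in $\sB^r/\sB^{r+1}$ by the scalar $\ct(\mu)+5r$.

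By the branching rule, $\nu=(2^a)$ occurs in $\sB^r_\mu$ only if $\mu\subset\nu$. Each of the $2r$ boxes of $\nu/\mu$ has content at most $1$. The corresponding eigenvalue of $E$ is
$$\ct(\nu)-\ct(\mu)-5r\ \leq\ -3r\,,$$
which is not $0$ for $r\geq1$. Hence, $E$ is injective on the elements of $\sB^1$ of type $\nu$. But $E$ kills primitive elements.
\end{proof}

\section{Consequences of symmetric relations}\label{rows}

A set $\G$ of relations in genus $2$, closed under relabeling, has {\em width at most $c$} if
\begin{enumerate}
\item[$\bullet$] $\cl(\G)$ is closed under splitting,
\item[$\bullet$] the markings of each $R\in\G$ can be colored with $c$ colors so that $\cl(R)$ is invariant under all permutations preserving the colors.
\end{enumerate}
By (i) and (ii) of Section \ref{spin}, the $3$-spin relations in genus $2$ have width at most $2$.

Let $\mathcal{I}(\G)$ be the span of $\langle\G\rangle$, the overloaded graphs, and the graphs with a relation inserted at a vertex of genus at most $1$.

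\begin{prop}\label{bound}
Let $\G$ have width at most $c$, and let $a>c+4$. Let
$$\rho\in\mathcal{I}(\G)\cap\St^{a+2}_{2,2a}\,.$$
If $\cl(\rho)$ is a primitive element of $\sM_{2a}$ of type $(2^a)$, then $\cl(\rho)=0$.
\end{prop}

\begin{proof}
The class $\cl(\rho)=\Pi\cl(\rho)$ has index $2(a+2)-2a=4$. By Lemmas \ref{tails} and \ref{standard}, it is a linear combination of classes
$$x=t(R)$$
of codimension $a+2$, where $t$ is a standard monomial and $R\in\sN_m$ is of one of two kinds:
\begin{enumerate}
\item[(1)] $R\in\cl(\G)$,
\item[(2)] $R$ has codimension $d>m+3$.
\end{enumerate}
After applying $\Pi$ once more, we may assume that every outer marking of $t$ belongs to a block.

Factor $t=t_-t_+$, where $t_-$ is the product of the classes $p_i$ and of the pairs joining two inner markings. Let $I$ be the set of inner markings which occur in $t_+$, and let
$$y=\Big(t_-\prod_{i\in I}b_{ii'}\Big)(R)\ \in\ \sM_I\,.$$
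By Lemma \ref{standard}, $x=t_+(y)$. The blocks of $t_+$ partition the union of $I$ and the outer markings. Counting codimensions, we find
\begin{equation}\label{sum}
4=\ind(y)+\sum_{\theta\text{ a block of }t_+}\ind(\theta)\,.
\end{equation}

In case (2), $y$ has codimension at least $d-(m-|I|)$. Then $\ind(y)\geq2(d-m)>4$, contradicting \eqref{sum}. So we are in case (1). The coloring of the markings of $R$ restricts to $I$, and $y$ is invariant under the permutations of $I$ which preserve the colors. If $x\neq0$, then $\ind(y)\geq0$ by Lemma \ref{negative}. By \eqref{sum}, $t_+$ has at most $4$ positive blocks.

If $t_+$ contains a pair joining two outer markings, then $x\in\sB^1$. Otherwise, each outer marking either lies in a positive block or is paired with an element of $I$. Group the outer markings by their positive block in the first case, and by the color of their partner in the second. There are at most $c+4$ groups, and $x$ is invariant under the permutations within each group. By Young's rule, the representation of $S_{2a}$ generated by $x$ involves only partitions with at most $c+4$ rows. The component of $x$ of type $(2^a)$ therefore vanishes.

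Projecting to type $(2^a)$, we conclude $\cl(\rho)\in\sB^1$. By Lemma \ref{brauer}, $\cl(\rho)=0$.
\end{proof}

\section{Relations from cusp forms}\label{cusp}

\subsection{Abelian surfaces}
Let $\Ab_2$ be the moduli stack of principally polarized abelian surfaces, with universal family $\mathcal{X}\to\Ab_2$. The Torelli map identifies $\M_2$ with the complement of the nonsingular divisor
$$[(\Ab_1\times\Ab_1)/S_2]\subset\Ab_2\,,$$
and $\V$ extends to $\Ab_2$. Let $\V_{a,a}\subset\V^{\otimes2a}$ be the irreducible symplectic local system with highest weight $(a,a)$. It is pure of weight $2a$.

We use the formula for the compactly supported Euler characteristic conjectured by Faber and van der Geer \cite{FvdG} and proven by Petersen \cite{Pet2}. For $a$ odd, the formula reads
\begin{equation}\label{euler}
e_c(\Ab_2,\V_{a,a})=-S[0,a+3]+s_{2a+4}\,\mathbb{L}^{a+2}-S[a+3]-1
\end{equation}
in the Grothendieck group of $\ell$-adic Galois representations. Here, $\mathbb{L}=\Q_\ell(-1)$, and $S[k]$ is the representation attached to elliptic cusp forms of weight $k$, which is pure of weight $k-1$.

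The term $S[0,a+3]$ is the sum of the $4$-dimensional spinor representations of the scalar Siegel cuspidal eigenforms of weight $a+3$. Of these, $s_{2a+4}$ are Saito-Kurokawa lifts, which together contribute
$$S[2a+4]+s_{2a+4}\big(\mathbb{L}^{a+1}+\mathbb{L}^{a+2}\big)\,.$$
The others are pure of weight $2a+3$. For example,
$$e_c(\Ab_2,\V_{7,7})=-S[18]-\mathbb{L}^8-1\,.$$
We will use only the dimensions of the weight graded pieces, which are the same in $\ell$-adic cohomology and in Hodge theory.

\begin{lem}\label{eis}
Let $a$ be odd. Then,
$$\dim\gr^W_{2a+4}H^3(\Ab_2,\V_{a,a})\geq s_{2a+4}\,,$$
and the restriction $H^3(\Ab_2,\V_{a,a})\to H^3(\M_2,\V_{a,a})$ is injective.
\end{lem}

\begin{proof}
The part of \eqref{euler} of weight $2a+2$ is $-s_{2a+4}\mathbb{L}^{a+1}$. Weight $2a+2$ therefore occurs with multiplicity at least $s_{2a+4}$ in the groups $H^k_c(\Ab_2,\V_{a,a})$ with $k$ odd. The group $H^1_c$ has weights at most $2a+1$. The group $H^5_c$ is dual to $H^1(\mathrm{Sp}_4(\Z),\V_{a,a})$, which vanishes by \cite{Rag}. So the weight occurs in $H^3_c$. The first claim follows from Poincar\'e duality,
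$$H^3(\Ab_2,\V_{a,a})\cong H^3_c(\Ab_2,\V_{a,a})^\vee(-2a-3)\,.$$

As a representation of $\mathrm{Sp}_4=\mathrm{Spin}_5$, $\V_{a,a}$ is the space of harmonic polynomials of degree $a$. Its restriction to $\mathrm{SL}_2\times\mathrm{SL}_2=\mathrm{Spin}_4$ is
$$\bigoplus_{j=0}^a\mathrm{Sym}^j\boxtimes\mathrm{Sym}^j\,.$$
We have $H^1(\Ab_1,\Q)=0$, and $H^0(\Ab_1,\mathrm{Sym}^j)=0$ for $j>0$. By the K\"unneth formula, $H^1(\Ab_1\times\Ab_1,\V_{a,a})=0$. The second claim then follows from the Gysin sequence.
\end{proof}

\subsection{Construction of the relations}

\begin{prop}\label{exist}
Let $a$ be odd. There is an $S_{2a}$-invariant subspace
$$\mathsf{E}_a\subset\sM^{a+2}_{2a}$$
of primitive elements which is a sum of at least $s_{2a+4}$ copies of $(2^a)$. Every element of $\mathsf{E}_a$ is the image under $\cl$ of a relation supported on graphs with a nonseparating edge.
\end{prop}

\begin{proof}
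Let $n=2a$. Let $\W\subset\V^{\otimes n}$ be the local system of traceless tensors of symmetry type $(a,a)$. By Weyl's construction, $\W$ is the tensor product of $\V_{a,a}$ with the representation $(a,a)$ of $S_n$.

The multiplication maps on the factors of the fiber power $\mathcal{X}^n\to\Ab_2$ split $\V^{\otimes n}[-n]$ off the direct image of $\Q$. Hence, $H^3(\Ab_2,\W)$ is a summand of the mixed Hodge structure $H^{n+3}(\mathcal{X}^n)$. The divisors $2x_i-K_C$ define an Abel-Jacobi map on the moduli space of curves of compact type,
$$\alpha:\M^{\mathrm{ct}}_{2,n}\to\mathcal{X}^n\,.$$
Consider the morphism of mixed Hodge structures
$$\varphi:H^3(\Ab_2,\W)\to H^{n+3}(U_n)\,,\qquad\varphi(\eta)=\Pi\big(\alpha^*\eta|_{U_n}\big)\,.$$
On the fibers over $\M_2$, the map $\alpha^*$ acts on each factor $H^1$ by multiplication by $2$. So under \eqref{image}, $\varphi$ is $2^n$ times the restriction to $\M_2$. By Lemma \ref{eis}, $\varphi$ is injective. We define
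$$\mathsf{E}_a=\Big\{\,\big(0,\partial\varphi(\eta)\big)\ \Big|\ \eta\in W_{n+4}H^3(\Ab_2,\W)\,\Big\}\ \subset\ \sA_n^{a+2}\,.$$

By \eqref{les}, $\mathsf{E}_a\subset\sN_n$. Since $\partial$ commutes with $\Pi$, we have $\mathsf{E}_a\subset\sM_n$. Under \eqref{image}, $c_{ij}$ is, up to sign, the symplectic contraction of two tensor factors, which kills $\W$. So the elements of $\mathsf{E}_a$ are primitive. Because of the sign twist noted in Section \ref{proj}, their type is the transpose $(2^a)$ of $(a,a)$.

The kernel of $\partial$ is the image of $H^{n+3}(\Mbar_{2,n})$, which is pure of weight $n+3$. Since $\varphi$ is injective and strict for the weight filtration, $\partial\varphi(\eta)=0$ implies $\eta\in W_{n+3}$. By Lemma \ref{eis}, the multiplicity of $(2^a)$ in $\mathsf{E}_a$ is at least $s_{2a+4}$.

It remains to represent the elements of $\mathsf{E}_a$ by graphs. The complement $Y$ of $\M^{\mathrm{ct}}_{2,n}$ in $\Mbar_{2,n}$ is the image of the gluing map
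$$\iota:\Mbar_{1,n+2}\to\Mbar_{2,n}\,.$$
Let $\eta\in W_{n+4}$. The connecting map for $Y$ sends $\alpha^*\eta$ to a class
$$z\in W_{n+4}H^{n+4}_Y(\Mbar_{2,n})\,.$$
By the dual of \cite[Proposition 8.2.5]{Del}, this lowest weight part is the image of $H^{n+2}(\Mbar_{1,n+2})$. The degree $n+2$ is even, and the even cohomology of $\Mbar_{1,n+2}$ is spanned by strata \cite{Pet1}. So $z=\iota_*\gamma$ for some $\gamma\in\St^{a+1}_{1,n+2}$. Enlarging the support from $Y$ to $Z_n$, we obtain
$$\cl(\iota_*\gamma)=\big(0,\partial(\alpha^*\eta|_{U_n})\big)\,.$$
Let $\rho=\Pi(\iota_*\gamma)$, computed in the strata algebra. Then $\cl(\rho)=(0,\partial\varphi(\eta))$, so $\rho$ is a relation. Every graph of $\rho$ has a nonseparating edge.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\G$ be the set of $3$-spin relations in genus $2$. It has width at most $2$, and $\PP_{2,2a}\subset\mathcal{I}(\G)$ by (iii) of Section \ref{spin}. Let
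$$\mathsf{K}_a=\cl^{-1}(\mathsf{E}_a)\subset\St^{a+2}_{2,2a}\,.$$
The space $\mathsf{K}_a$ consists of relations and surjects onto $\mathsf{E}_a$ by Proposition \ref{exist}. Since $a\geq7>2+4$, Proposition \ref{bound} shows that $\cl$ kills $\mathsf{K}_a\cap\PP_{2,2a}$. The image of $\mathsf{K}_a$ in $\St^*_{2,2a}/\PP_{2,2a}$ therefore has $\mathsf{E}_a$ as an $S_{2a}$-equivariant quotient. \qed

\subsection{Proof of Theorem \ref{infinite}}
We may assume $m\geq1$. Let $\G$ consist of the $3$-spin relations in genus $2$ and the forgetful pull-backs $\pi^*R$ of all relations $R$ in genus $2$ with at most $m$ markings. The consequences in question lie in $\mathcal{I}(\G)$.

We check that $\G$ has width at most $m+1$. The class $\cl(\pi^*R)$ is symmetric in the added markings. If $S$ contains at most one marking of $R$, then $\xi_S^*\pi^*R$ is again a forgetful pull-back of $R$. Otherwise, it is pulled back from the restriction of $R$ to a divisor with a rational tail. Modulo relations on the tail, write this restriction as $\sum_jR_j\otimes w_j$ with the $w_j$ linearly independent in cohomology. Each $R_j$ is then a relation with fewer markings than $R$. So \eqref{split} holds.

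Choose an odd $a>m+5$. Then $a\geq7$, so $s_{2a+4}>0$. By Propositions \ref{bound} and \ref{exist}, a relation representing a nonzero element of $\mathsf{E}_a$ does not lie in $\mathcal{I}(\G)$. \qed

\section{Gluing}\label{last}

\subsection{Two operations}\label{two}
Fix a relation $\rho\in\St^9_{2,14}\setminus\PP_{2,14}$. We use property (iv) of Section \ref{spin} in two ways.

First, for $x\in\St^*_{g,n}$, we have
$$\pi_*(\psi_{n+1}\,\pi^*x)=(2g-2+n)\,x\,.$$
So a relation outside $\PP$ stays outside $\PP$ when a marking is added. In particular,
$$\rho'=\pi^*\rho\ \notin\ \PP_{2,15}\,.$$

Second, let $\Gamma$ be a stable tree with classes $x_1,\ldots,x_N\notin\PP$ at $N$ of its vertices and the class $1$ at the others. Let
$$x=\xi_{\Gamma*}(x_1\otimes\cdots\otimes x_N\otimes1)\,.$$
Suppose that integrating $\xi_\Gamma^*x$ against cohomology classes on the other vertices yields a nonzero multiple of $x_1\otimes\cdots\otimes x_N$. Then $x\notin\PP$. Indeed, the integration kills $\PP$ at the other vertices, while $x_1\otimes\cdots\otimes x_N$ is nonzero in the tensor product of the quotients $\St^*/\PP$.

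To calculate $\xi_\Gamma^*x$, we use the excess intersection formula \cite[Appendix A]{GP}. If every edge of $\Gamma$ has markings on both sides, a stable curve has at most one node of the type of each edge. The formula then has a single term,
\begin{equation}\label{excess}
\xi_\Gamma^*\,\xi_{\Gamma*}\,y=y\cdot\prod_{e}(-\psi_e-\psi_e')\,,
\end{equation}
where $\psi_e$ and $\psi'_e$ are the cotangent classes at the two ends of the edge $e$.

\subsection{Proof of Theorem \ref{higher}}
By adding markings, it suffices to treat $n=15$ with $g\geq3$, and $n=0$ with $g\geq135$.

In the first case, attach to the last marking of $\rho'$ a vertex of genus $h=g-2$ carrying one further marking. Let $\psi'$ be the cotangent class at the node on the new vertex. Integrating \eqref{excess} against $(\psi')^{3h-2}$ yields
$$-\rho'\cdot\int_{\Mbar_{h,2}}(\psi')^{3h-1}=-\frac{\rho'}{24^h\,h!}\,.$$
The glued relation is therefore not in $\PP_{g,15}$.

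In the second case, choose distinct integers $h_1,\ldots,h_{14}\geq3$ with sum $g-2$. This is possible since $3+4+\cdots+16=133$. Attach an unmarked tail of genus $h_i$ at the $i$-th marking of $\rho$. On this tail, we integrate against
$$(\psi_i')^{h_i-2}\,\lambda_{h_i}\lambda_{h_i-1}\,.$$
The class $\lambda_h\lambda_{h-1}$ vanishes on the boundary of $\Mbar_{h,1}$, and
$$\int_{\Mbar_{h,1}}\psi^{h-1}\lambda_h\lambda_{h-1}\neq0\,,$$
see \cite{Fab}. So only graphs in which the $14$ tails remain nonsingular contribute to the excess intersection formula.

Such a graph has a unique contraction to $\Gamma$. The vertex of largest genus must lie in the tail of that genus, and by stability it is the whole tail. The same then holds for the other tails in decreasing order of genus. Hence, \eqref{excess} is the only contribution, and the integral is a nonzero multiple of $\rho$. \qed

\subsection{Proof of Theorem \ref{chow}}
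Let $\Gamma$ be the tree with a central vertex of genus $0$ carrying $3$ markings, joined to $N$ vertices of genus $2$ carrying $14$ markings each. Let
$$x_N=\xi_{\Gamma*}\big((\rho')^{\otimes N}\otimes1\big)\ \in\ \St^*_{2N,\,14N+3}\,.$$
By \eqref{excess}, the integral of $\xi_\Gamma^*x_N$ over the central vertex is
$$(-1)^N(\rho')^{\otimes N}\int_{\Mbar_{0,N+3}}\psi_1\cdots\psi_N=(-1)^NN!\,(\rho')^{\otimes N}\,.$$
By Section \ref{two}, $x_N\notin\PP$. Pixton's conjecture in Chow then implies that $x_N$ is nonzero in Chow. But the class of $x_N$ is obtained from $[\rho]^{\times N}$ by pull-back and push-forward. So $[\rho]^{\times N}\neq0$. \qed

\begin{thebibliography}{99}

\bibitem{AC} E. Arbarello and M. Cornalba, {\em Combinatorial and algebro-geometric cohomology classes on the moduli spaces of curves}, J. Algebraic Geom. {\bf 5} (1996).

\bibitem{CLS} S. Canning, H. Larson, and J. Schmitt, {\em The Gorenstein property and Pixton's conjecture for compact type moduli}, preprint (2024).

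\bibitem{Del} P. Deligne, {\em Th\'eorie de Hodge III}, Publ. Math. IH\'ES {\bf 44} (1974).

\bibitem{Fab} C. Faber, {\em A conjectural description of the tautological ring of the moduli space of curves}, in Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem{FvdG} C. Faber and G. van der Geer, {\em Sur la cohomologie des syst\`emes locaux sur les espaces de modules des courbes de genre 2 et des surfaces ab\'eliennes I, II}, C. R. Math. Acad. Sci. Paris {\bf 338} (2004).

\bibitem{FM} W. Fulton and R. MacPherson, {\em A compactification of configuration spaces}, Ann. of Math. {\bf 139} (1994).

\bibitem{Get} E. Getzler, {\em Intersection theory on $\Mbar_{1,4}$ and elliptic Gromov-Witten invariants}, J. Amer. Math. Soc. {\bf 10} (1997).

\bibitem{GP} T. Graber and R. Pandharipande, {\em Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. {\bf 51} (2003).

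\bibitem{Har} G. Harder, {\em Eisensteinkohomologie und die Konstruktion gemischter Motive}, Lecture Notes in Math. {\bf 1562}, Springer, 1993.

\bibitem{Jan} F. Janda, {\em Relations on $\Mbar_{g,n}$ via equivariant Gromov-Witten theory of $\mathbb{P}^1$}, Algebr. Geom. {\bf 4} (2017).

\bibitem{Jan2} F. Janda, {\em Frobenius manifolds near the discriminant and relations in the tautological ring}, Lett. Math. Phys. {\bf 108} (2018).

\bibitem{KM} N. Kawazumi and S. Morita, {\em The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. {\bf 3} (1996).

\bibitem{Keel} S. Keel, {\em Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans. Amer. Math. Soc. {\bf 330} (1992).

\bibitem{Loo} E. Looijenga, {\em Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel-Jacobi map}, J. Algebraic Geom. {\bf 5} (1996).

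\bibitem{Naz} M. Nazarov, {\em Young's orthogonal form for Brauer's centralizer algebra}, J. Algebra {\bf 182} (1996).

\bibitem{Pan} R. Pandharipande, {\em A calculus for the moduli space of curves}, Proc. Sympos. Pure Math. {\bf 97.1}, Amer. Math. Soc., 2018.

\bibitem{PPZ} R. Pandharipande, A. Pixton, and D. Zvonkine, {\em Relations on $\Mbar_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. {\bf 28} (2015).

\bibitem{Pet1} D. Petersen, {\em The structure of the tautological ring in genus one}, Duke Math. J. {\bf 163} (2014).

\bibitem{Pet2} D. Petersen, {\em Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. {\bf 275} (2015).

\bibitem{Pet3} D. Petersen, {\em Tautological rings of spaces of pointed genus two curves of compact type}, Compos. Math. {\bf 152} (2016).

\bibitem{PTY} D. Petersen, M. Tavakol, and Q. Yin, {\em Tautological classes with twisted coefficients}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 54} (2021).

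\bibitem{PT} D. Petersen and O. Tommasi, {\em The Gorenstein conjecture fails for the tautological ring of $\Mbar_{2,n}$}, Invent. Math. {\bf 196} (2014).

\bibitem{Pix} A. Pixton, {\em Conjectural relations in the tautological ring of $\Mbar_{g,n}$}, arXiv:1207.1918.

\bibitem{Rag} M. S. Raghunathan, {\em Cohomology of arithmetic subgroups of algebraic groups I}, Ann. of Math. {\bf 86} (1967).

\bibitem{Tel} C. Teleman, {\em The structure of 2D semi-simple field theories}, Invent. Math. {\bf 188} (2012).

\bibitem{Voe} V. Voevodsky, {\em A nilpotence theorem for cycles algebraically equivalent to zero}, Internat. Math. Res. Notices (1995).

\end{thebibliography}

\end{document}
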